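\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{remark}{Remark}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\ii}{{\mathbf i}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\Pol}{{\mathcal P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}
\title[Beyond Condition A]{Beyond Condition A: compact Dupin hypersurfaces with four principal curvatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dorfmeister and Neher proved, and Chi reproved geometrically, that an isoparametric hypersurface satisfying Condition A with multiplicities $\{3,4\}$ or $\{7,8\}$ is of OT-FKM type. Condition A was later removed in the classification of isoparametric hypersurfaces with four principal curvatures. Recently the constancy of the principal curvatures was relaxed to the Dupin condition together with the constancy of their cross ratio.

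In this paper, we keep only the Dupin condition. We classify, up to Lie equivalence, all compact proper Dupin hypersurfaces with four principal curvatures in $S^n$, $n\geq 11$. Each is an explicit quartic, obtained by deforming an isoparametric hypersurface by at most two quadratic forms that vanish on its focal submanifolds. The result covers the exceptional pairs $\{3,4\},\{4,5\},\{6,9\},\{7,8\}$, and indeed every multiplicity pair other than $\{1,1\},\{1,2\},\{1,3\},\{2,2\}$.
\end{abstract}

\maketitle

\section{Introduction}
A hypersurface in $S^n$ is \emph{proper Dupin} if its principal curvatures have constant multiplicities and each is constant along its own principal foliation. This property is invariant under Lie sphere transformations; we refer to~\cite{Ce} for background. The basic examples are the isoparametric hypersurfaces, whose principal curvatures are constant. When there are four of them, the hypersurface is a level set of a Cartan-M\"unzner quartic $F$, which satisfies $|\nabla F|^2=16|x|^6$, and its focal submanifolds are $M_\pm=F^{-1}(\pm1)\cap S^n$~\cite{Mu}. Those built from Clifford systems~\cite{OT},~\cite{FKM} are said to be of OT-FKM type.

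Condition A of Ozeki and Takeuchi asks that all shape operators of $M_+$ have the same kernel at some point. Dorfmeister and Neher~\cite{DN} showed that, apart from the homogeneous example of multiplicities $\{2,2\}$, it forces the OT-FKM type. Chi~\cite{Ch1} gave a geometric proof, centered on the pairs $\{3,4\}$ and $\{7,8\}$. This theorem became a step in the classification~\cite{CCJ1},~\cite{Ch2}, according to which every isoparametric hypersurface with four principal curvatures is of OT-FKM type, or is homogeneous of multiplicities $\{2,2\}$ or $\{4,5\}$.

The hypothesis that remains is the constancy of the principal curvatures. After partial results of Miyaoka~\cite{Mi} and of Cecil, Chi and Jensen~\cite{CCJ2}, it was shown by Ge, Li, Wang, Xie and Zhou~\cite{GL} that a compact proper Dupin hypersurface whose four principal curvatures have constant cross ratio (the Lie curvature) is Lie equivalent to an isoparametric one. The examples of Pinkall and Thorbergsson~\cite{PT} and of Miyaoka and Ozawa~\cite{MO} show that this fails without the assumption on the Lie curvature.

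In this paper, we determine what happens without that assumption. Let $F$ be a Cartan-M\"unzner quartic and $G=(|x|^4+F)/2$. For a symmetric matrix $C$ we write $C(x)=\la Cx,x\ra$. We call $(C,P,\varphi)$ \emph{deformation data} for $F$ if
\begin{itemize}
\item $0\leq\varphi<\pi/2$, and $C$ is a symmetric matrix with $C(x)=0$ on $M_+$ and operator norm $\|C\|<\cos\varphi$;
\item $P=0$ when $\varphi=0$, while for $\varphi>0$, $P$ is a symmetric matrix with $P(x)=0$ on $M_-$, $P^2=I$ and $PC=-CP$.
\end{itemize}
Put $S=\cos^2\varphi\, I-C^2$ and $C'=(I-C^2)^{1/2}P$, and pick $\theta$ with $\varphi<\theta<\arccos\|C\|$. Let $M(F,C,P,\varphi)$ be the set of $x\in S^n$ such that
\begin{equation}\label{main}
\begin{split}
\big(\cos\varphi\cos\theta+C(x)\big)^2-\big(\sin\varphi\sin\theta&+C'(x)\big)^2\\
&=G(S^{1/4}x)-P(S^{1/4}x)^2.
\end{split}
\end{equation}
Different $\theta$ give parallel hypersurfaces. Our result, Theorem~\ref{Th}, is that \emph{these are compact proper Dupin hypersurfaces with four principal curvatures, and for $n\geq11$ there are no others up to Lie equivalence}. In particular, for the pairs $\{3,4\}$ and $\{7,8\}$, every compact proper Dupin hypersurface is an explicit deformation of one of OT-FKM type, with neither Condition A nor any constancy assumed. The isoparametric classification is used only at the very end, to name $F$. The dimensions $n=5,7,9$ are not settled here.

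In Section 2, we review the Lie sphere setup and derive from compactness a nondegeneracy property of the covariant derivative of the shape operator. The ball bundle decomposition and the iterated sphere bundles used there go back to Thorbergsson~\cite{Th}.

Section 3 studies functions that are polynomial along the curvature spheres. The linear ones lead to Codazzi tensors, a device used for Dupin submanifolds in~\cite{DFT}.

In Section 4, we combine this with the Kawamata-Viehweg vanishing theorem to show that the spheres tangent to the hypersurface satisfy a quartic equation. This is where $n\geq11$ is needed.

Section 5 brings the quartic into a normal form. A critical point of the Lie curvature produces a closed configuration of normal circles, of the kind considered by Miyaoka~\cite{Mi} when the Lie curvature is constant. It singles out a round metric on $S^n$, and we prove that the antipodal map of this metric is a symmetry.

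Section 6 verifies that~\eqref{main} is proper Dupin, and Section 7 completes the classification.

\section{Compact Dupin hypersurfaces in Lie sphere geometry}
Let $M\subset S^n$ be a compact connected embedded proper Dupin hypersurface with unit normal $\nu$, shape operator $A$, principal curvatures $\lambda_1>\cdots>\lambda_4$ and principal distributions $D_i$ of ranks $m_i$; indices are taken mod $4$. It is known that $M$ is real analytic~\cite{CCJ3}, that $m_i=m_{i+2}$~\cite{Th},~\cite{Mu}, and that $m_1=m_2$ only when $m_1\leq 2$~\cite{St}. Thus $n=2(m_1+m_2)+1$, and $m_1\neq m_2$ when $n\geq11$. The leaves of $D_i$ are round spheres, which are the fibers of a bundle $\pi_i:M\to\K_i$.

Let $V=\R^{n+1}\oplus\C$, with points $y=(x,t)$ and quadratic form $Q(y)=\la y,y\ra=|x|^2-|t|^2$. A Lie sphere transformation amounts to a change of this orthogonal splitting. To $p\in M$ we attach the null plane
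$$L_p=\operatorname{span}\{(p,1),(\nu,\ii)\},\qquad \ii=\sqrt{-1}.$$
We call it a \emph{line of $M$} in the quadric ${\mathcal Q}=\{Q=0\}$, and we identify $L_p^\perp/L_p$ with $T_pM$. For a section $Y=a(p,1)+b(\nu,\ii)$ of $L$,
\begin{equation}\label{dY}
dY(e)\equiv\ell_i(Y)e \mod L,\qquad e\in D_i,\qquad \ell_i(Y):=a-b\lambda_i.
\end{equation}
The kernel of $\ell_i$ is spanned by the curvature sphere, or \emph{focal point}, $K_i=\lambda_i(p,1)+(\nu,\ii)$. It defines a spacelike immersion of $\K_i$ into ${\mathcal Q}$. By~\eqref{dY}, away from the focal points the lines sweep out an immersed hypersurface of ${\mathcal Q}$, whose tangent space at $y\in L$ is $L^\perp/\R y$.

Let $K(u)\in V$ be a local lift of $\K_i$. The vectors $(p,1)$, $p\in\pi_i^{-1}(u)$, span a Lorentzian space ${\mathcal N}_u$ of dimension $m_i+2$, which represents the normal space of $\K_i$. The lines of $M$ over $u$ are the planes spanned by $K(u)$ and a null vector $\xi\in{\mathcal N}_u$. Near $\xi=0$, the map
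\begin{equation}\label{chart}
(u,\xi)\mapsto[K(u)+\xi],\qquad \xi\in{\mathcal N}_u,
\end{equation}
is a chart of ${\mathcal Q}$, in which these lines fill the set $\la\xi,\xi\ra=0$. Let $A_\xi$ be the shape operator of $\K_i$, which is linear in $\xi$. For a null $\xi\in L_p$ its eigenspaces are $d\pi_i(D_j)$, $j\neq i$, and its eigenvalues $a_j(\xi)$ are determined by $\xi+a_jK\in\R K_j$. Since $K_i$ corresponds to $a=\infty$, the extreme eigenvalues are $a_{i\pm1}$.

Fix any splitting of $V$ and normalize null vectors by $|x|=1$, $t=e^{\ii\tau}$. The rays of $L_p$ form a circle, along which $x(\tau)$ is a unit speed geodesic. The rays $\pm K_i$ cut it into eight arcs.

\begin{lemma}\label{sheets}
Each of the eight families of arcs fills the graph of a $1$-Lipschitz function $\tau_j$ on $S^n$. This identifies $S^n$ with the double mapping cylinder of $\K_i\leftarrow M\rightarrow\K_{i+1}$, for every $i$.
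\end{lemma}

\begin{proof}
A family of arcs, with the leaves collapsed at the two ends, is such a cylinder. Project it to $S^n$ by $x$. In the interior this is a local diffeomorphism, because the timelike vector $\partial_\tau$ is not in $L^\perp$. At an end, the normal part of $\partial_\tau$ is timelike. Hence $\la\xi,\xi\ra$ is a unit times $(\tau-\alpha(x))^2-\beta(x)$. By the Lorentzian signature, $\beta\geq0$ and $\beta$ vanishes exactly on the projection of the focal submanifold. The two halves of the cone are therefore the graphs of $\alpha\pm\sqrt\beta$. So the projection is a covering, and hence a homeomorphism. Finally, $|\nabla\tau_j|=1$ off a set of codimension at least two.
\end{proof}

Recall that $\nabla A$ is a symmetric trilinear form.

\begin{lemma}\label{nondeg}
Let $j=i\pm1$ and let $k,l$ be the other two indices. At each point of an open dense subset of $M$ there is $e\in D_i$ such that
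$$D_j\to(D_k\oplus D_l)^*,\qquad v\mapsto\nabla A(e,v,\cdot),$$
is injective.
\end{lemma}

\begin{proof}
We use homology mod $2$. By Lemma~\ref{sheets}, $S^n\setminus\K_i$ retracts onto $\K_j$, and a leaf of $D_i$ links $\K_i$ once. So this leaf is nonzero in $H_*(\K_j)$, and some $\beta\in H^{m_i}(M)$ is nonzero on it. Likewise some $\alpha\in H^{m_j}(\K_i)$ is nonzero on a leaf $\Sigma$ of $D_j$. Map the sphere bundle
$$Z=\{(p,p')\in\Sigma\times M:\pi_i(p)=\pi_i(p')\}$$
to $M$ by $p'$. Then $\pi_i^*\alpha\cup\beta$ is nonzero on $Z$. The class of $Z$ vanishes in $\K_i$, since the map factors through $\Sigma$. By the Mayer-Vietoris sequence it is nonzero in $\K_j$. Hence the analytic map $Z\to\K_j$ is an immersion at some $(p,p')$. This says that the $a_j$-eigenspaces of $A_\xi$ and $A_{\xi'}$ meet trivially, where $\xi=(p,1)$ and $\xi'=(p',1)$.

Join $\xi$ to a multiple of $\xi'$ by a regular curve $\xi(s)$ of null normals that is a quadratic polynomial in $s$ and traces a circle of the leaf. Write $A(s)$ and $a(s)$ for the shape operator and its $j$th eigenvalue. Suppose injectivity fails for the velocity $e$ of the circle at every $s_0$, and let $v\neq 0$ be in the kernel. The $D_k$-component of the derivative of $D_j$ along $e$ is $\nabla A(e,\cdot,\cdot)/(\lambda_j-\lambda_k)$, and similarly for $l$. So $d\pi_i(v)$, again denoted $v$, is within $O((s-s_0)^2)$ of the eigenspace at $s$, and
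$$f(s):=\la(A(s)-a(s))v,v\ra=O((s-s_0)^4).$$
As $A(s)$ is quadratic, $a'''(s_0)=0$ for all $s_0$. Then $f$ is quadratic, and so $f\equiv0$. Since $a$ is an extreme eigenvalue, $v$ is an $a(s)$-eigenvector for all $s$, a contradiction. Thus injectivity holds somewhere, and analyticity finishes the proof.
\end{proof}

\section{Polynomials along the curvature spheres}
Let $\psi=(\psi_1,\dots,\psi_4)$ be nowhere zero analytic functions on a connected open subset of $M$. Let $\Pol_k(\psi)$ be the space of analytic sections $\sigma$ of $\operatorname{Sym}^kL^*$ over this set with the following property: for each $i$, locally along each leaf of $D_i$, the section $\psi_i\sigma$ is the restriction of a form of degree $k$ on $V$.

\begin{lemma}\label{bound}
$\dim\Pol_k(\psi)$ is at most the coefficient of $z^k$ in $(1+z)^4/(1-z)^{n+1}$.
\end{lemma}

\begin{proof}
The lowest order Taylor term of $\sigma$ at a point $p$ is a polynomial in $(v_1,\dots,v_4)\in\bigoplus D_i$ with values in $\operatorname{Sym}^kL_p^*$. It suffices to bound the span of these terms.

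Fix $i$ and parametrize the null normals of $\K_i$ stereographically, so that $\xi(u,v)$ is linear in $1,v,|v|^2$. We arrange that $p$ is the origin and that $v=0$ is tangent to $\bigoplus_{j\neq i}D_j$. The coefficient of $a^{k-r}b^r$ in $\psi_i\sigma(aK+b\xi)$ is, for each $u$, a polynomial of degree at most $r$ in $v$ and $|v|^2$. So a term $h(v)|v|^{2l}$ with $h$ harmonic and homogeneous occurs in it only if $\deg h+l\leq r$. This property passes to the lowest order term, in which $b$ is a multiple of $\ell_i$.

Thus the coefficient of $\prod_ih_i(v_i)|v_i|^{2l_i}$ is a binary form divisible by $\prod_i\ell_i^{\deg h_i+l_i}$. The generating function of all such polynomials is
$$(1-z)^{-2}\prod_i\frac{1-z^2}{(1-z)^{m_i+1}}=\frac{(1+z)^4}{(1-z)^{n+1}}.\qedhere$$
\end{proof}

\begin{lemma}\label{linear}
{\rm (1)} Every element of $\Pol_1(1,1,1,1)$ is the restriction of a linear form on $V$.

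{\rm (2)} Suppose $m_1+m_2\geq4$ and $\dim\Pol_1(\psi)\geq3$. Then on some open set there is a nowhere zero function $\psi_0$ such that $\psi_0\Pol_1(\psi)$ consists of restrictions of linear forms.
\end{lemma}

\begin{proof}
Let $\beta$ be the $1$-form equal to $d\log|\psi_i|$ on $D_i$, and let $\Omega=d\beta$, which vanishes on each $D_i\times D_i$. We differentiate all quantities linear in $\sigma$ with the connection twisted by $\beta$. Subscripts $a,b,c$ refer to an orthonormal principal frame.

For $\sigma\in\Pol_1(\psi)$ put $f=\sigma(p,1)$, $h=\sigma(\nu,\ii)$, $s=\nabla f$ and $w=s+fp+h\nu$. The definition of $\Pol_1$ gives $\nabla_ah=-\lambda_as_a$. So $\nabla_bw=\sum_aR_{ab}e_a$ is tangent to $M$. Along a leaf of $D_i$, the vector $\psi_iw$ differs from a constant by a normal field of that round sphere. Hence the diagonal blocks of $R$ are scalars $\mu_i$. Let $\mu$ be the operator that they form.

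The $p$- and $\nu$-components of the curvature identity for $w$ are
$$R_{bc}-R_{cb}=\Omega_{cb}f,\qquad \lambda_cR_{cb}-\lambda_bR_{bc}=\Omega_{cb}h.$$
Therefore $R=W(h+fA)+\mu$, where $W$ is the symmetric operator with zero diagonal blocks and $W_{ab}=\Omega_{ab}/(\lambda_a-\lambda_b)$ otherwise. The tangential component is $R_{ab;c}-R_{ac;b}=\Omega_{cb}s_a$. At a point where $f=h=0$, and at every point if $\Omega\equiv0$, it reads
$$(\lambda_b-\lambda_c)(W_{ab}s_c+W_{ac}s_b+W_{bc}s_a)=\mu_{ac;b}-\mu_{ab;c}.$$
Let $s^i$ be the $D_i$-component of $s$. For orthonormal $e_a,e_b\in D_i$ and $e_c\notin D_i$, the right side vanishes. A nonzero product of two real linear forms is not definite in two or more variables, so
\begin{equation}\label{W1}
W(D_i,\cdot)=0\quad\text{if }m_i\geq2\text{ and }s^i\neq0.
\end{equation}
For $e_a,e_b,e_c$ in distinct $D_i,D_j,D_k$, we get
\begin{equation}\label{W2}
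W_{ab}s_c+W_{ac}s_b+W_{bc}s_a=-\mu[ijk]\,\nabla A(e_a,e_b,e_c),
\end{equation}
where $\mu[ijk]$ is the second divided difference of the values $\mu_i$ at the nodes $\lambda_i$. If two of these four numbers vanish, then all of them do.

(1) Here $W=0$. By Lemma~\ref{nondeg}, at a generic point each index belongs to a triple on which $\nabla A\neq0$. So all $\mu[ijk]$ vanish and $R=\alpha I+\alpha'A$. The Codazzi equation for $R$ gives $d\alpha+\lambda_jd\alpha'=0$ on $D_i$ for all $j\neq i$, so that $\alpha,\alpha'$ are constant. Then $v=w-\alpha p+\alpha'\nu$ is constant, $f=\la v,p\ra+\alpha$ and $h=\la v,\nu\ra-\alpha'$.

(2) Let $U_p\neq0$ be the space of those $\sigma\in\Pol_1(\psi)$ that vanish on $L_p$. Let $J$ be the set of $i$ such that $s^i(p)\neq0$ for some $\sigma\in U_p$. We work on an open set where $\dim U_p$ and $J$ are constant and Lemma~\ref{nondeg} applies. If $\sigma_p\in U_p$ is a smooth family and $e_b\in D_j$ with $j\notin J$, then differentiating $\sigma_p|_{L_p}=0$ shows that $e_b(\sigma_p)\in U_p$. In particular $J\neq\emptyset$, since otherwise $U_p$ would be constant and hence zero.

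Choose the family so that $s^i\neq0$ for all $i\in J$. The vector field $p\mapsto s(\sigma_p)(p)$ lies in $D_J=\bigoplus_{i\in J}D_i$, and its derivative along such an $e_b$ lies in $\R e_b+D_J$. So for distinct $j,k\notin J$,
$$\sum_{i\in J}\frac{\nabla A(s^i,e_b,e_c)}{\lambda_i-\lambda_k}=0,\qquad e_b\in D_j,\ e_c\in D_k,$$
and the same holds with $\lambda_j$ in place of $\lambda_k$. When $|J|\leq2$, these equations give $\nabla A(s^i,D_j,D_k)=0$ for each $i\in J$. This contradicts Lemma~\ref{nondeg} if $|J|=1$. It does so as well if $J=\{i,i+2\}$ and $m_i=1$, because $D_{i+1}$ cannot inject into $D_{i+2}^*$. Hence $J$ contains an $i$ with $m_i\geq2$, and a second index $i'$.

Suppose $W\neq0$. By~\eqref{W1} and~\eqref{W2},
$$W_{bc}s_a=-\mu[ijk]\nabla A(e_a,e_b,e_c),\qquad e_a\in D_i.$$
So at most one divided difference vanishes. On every triple containing $i$ with $\mu[ijk]\neq0$, the form $\nabla A$ annihilates $D_i\cap s^\perp$. Applying Lemma~\ref{nondeg} to both neighbors of $i$, we find that the divided difference of $\{i-1,i,i+1\}$ vanishes and that $m_i-1\leq m_{i-1}$. As $m_1+m_2\geq4$, all multiplicities are at least $2$. The same argument then applies to $i'$ and yields a second vanishing divided difference, which is absurd.

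Thus $\Omega=0$ on our open set. Write $\beta=d\log\psi_0$ locally and apply (1).
\end{proof}

\section{The quartic of tangent spheres}
Let $X$ be the Zariski closure of the union of the lines of $M$ in the complex quadric ${\mathcal Q}\subset\PP^{n+2}$. It is irreducible by analyticity. By Lemma~\ref{bound} it has dimension $n$ and degree at most $16$. So it is cut out on ${\mathcal Q}$ by a real form $\Phi$ of degree $d\leq8$.

Along a complexified line $L_p$, the nearby complex lines sweep out a smooth hypersurface except at the four focal points. There we complete it by the germ $\la\xi,\xi\ra=0$ of~\eqref{chart}, which is normal since $m_i+2\geq3$. We obtain a divisor ${\mathcal X}\subset X$ in a neighborhood of the line. Being normal, it is locally isomorphic to the normalization $X^\nu$. Along the line, the gradient of a local equation of ${\mathcal X}$ is tangent to the line, and it vanishes exactly at the four focal points, to first order. As $T{\mathcal Q}\simeq T^*{\mathcal Q}(2)$, this gradient is a section of $\OO({\mathcal X})\otimes T\PP^1(-2)$. Hence $\OO({\mathcal X})$ has degree $4$ on the line. It follows that $d\geq4$ and, by adjunction, that the canonical sheaf $\omega$ of $X^\nu$ has degree $3-n$ on the line.

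\begin{lemma}\label{adjoint}
Let $m_1\neq m_2$. Real sections of $\OO(k)$ on $X^\nu$ restrict injectively to $\Pol_k(1,1,1,1)$. There is a $\psi$, on a small open set, such that real sections of $\omega(n-3+k)$ restrict injectively to $\Pol_k(\psi)$ for all $k$.
\end{lemma}

\begin{proof}
A section of $\OO(k)$ is holomorphic at the vertex of the cone in~\eqref{chart} and has degree at most $k$ on its generators. So it is a polynomial in $\xi$ of degree at most $k$. Injectivity follows from Zariski density.

The bundle $\omega(n-3)$ is trivial on each line. Choose a real generator $\eta$ of it along the lines over a small open set, and write sections of $\omega(n-3+k)$ as $\sigma\eta$. Let $\varpi$ be the product of a volume form in $u$ and the residue of $d\xi/\la\xi,\xi\ra$. It generates $\omega$ at the vertex and at the nonfocal points of~\eqref{chart}. Near $K_j$, where $a_j(\xi)=1$, the family of lines is the blowup of ${\mathcal X}$ along $\K_j$, and a generator of $\omega$ vanishes there to order $m_j-1$. A rational function on $\C$ without zeros or poles is constant. Hence
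$$\eta=\psi_i\,\chi\,\varpi,\qquad \chi=\prod_{j\neq i}(1-a_j(\xi))^{m_j-1},$$
for a nowhere zero function $\psi_i$ on $M$.

Since $m_1\neq m_2$, the factors $z-a_{i+2}$ and $(z-a_{i-1})(z-a_{i+1})$ occur in $\det(z-A_\xi)$ with different multiplicities. Their coefficients are thus rational functions on the cone and are integral over its normal coordinate ring. So they are polynomials, and $\chi$ is a polynomial with $\chi(0)=1$. Therefore $\psi_i\sigma$ is holomorphic at the vertex, and we conclude as before.
\end{proof}

\begin{proposition}\label{quartic}
If $n\geq11$, then $d=4$. Moreover, $\Phi$ is a reduced local equation of ${\mathcal X}$ at every point of every line of $M$.
\end{proposition}

\begin{proof}
Let $X_n\to X^\nu$ be a resolution defined over $\R$, with canonical class $K$ and with $H$ the pullback of the hyperplane class. Let $X_j$ be the intersection of $n-j$ general hyperplane sections, and let $g$ be the genus of $X_1$. This curve maps birationally to a curve of bidegree $(d,d)$ on a quadric surface, so $g\leq(d-1)^2$.

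Through a very general real point of a line of $M$ pass the cones over four leaves. They are rational, and their tangent spaces span that of $X$. So the maximal rationally connected fibration of $X_n$ is constant, and $H^i(X_n,\OO)=0$ for $i>0$~\cite[IV.3, IV.5]{Ko}. The Kawamata-Viehweg theorem~\cite[4.3.1]{La} says that $H^i(X_j,K_{X_j}+kH)=0$ for $i,k>0$. By duality and induction, $H^i(X_j,\OO)=0$ for $0<i<j$. Lemmas~\ref{linear} and~\ref{adjoint} give $h^0(X_n,H)=n+3$, whence $h^0(X_2,H)=5$.

For $k\geq1$, the number $h^0(K+kH)=\chi(K+kH)$ is a polynomial in $k$ of degree $n$. It vanishes for $1\leq k\leq n-4$, by the degree on lines, and its value at $0$ is $(-1)^n$. Hence
\begin{equation}\label{series}
\sum_{k\geq1}h^0(K+kH)z^k=\frac{z^{n-3}c(z)}{(1-z)^{n+1}},\qquad c(z)=c_0+c_1z+c_2z^2+c_3z^3+z^4,
\end{equation}
where $c(1)=2d$, and $c_0\in\{0,1\}$ by Lemma~\ref{bound}. The adjunction sequences and the vanishing above give
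$$p_g(X_3)=c_0,\qquad p_g(X_2)=3c_0+c_1,\qquad g=3c_0+2c_1+c_2.$$
The space $U=H^0(K+(n-2)H)$ has dimension $(n+1)c_0+c_1\geq(n+3)c_0$. So $c_1\geq0$, and
\begin{equation}\label{genus}
g=d-1+2(c_0+c_1)+c(-1)/2.
\end{equation}

We claim that $64$ divides $c(-1)$. By~\cite{BEH}, a graded maximal Cohen-Macaulay module over $\C[V]/(Q)$ is a sum of shifts of the ring and of two spinor modules. The latter correspond to the two families of maximal isotropic subspaces, and each is the cokernel of a square matrix of linear forms of size $2^{(n+1)/2}$. Multiply a Hilbert series by $(1-z)^{n+2}$ and evaluate at $z=-1$. This gives $0$ for a free module, $\pm2^{(n+1)/2}$ for a shifted spinor module, and $2c(-1)$ for the module in~\eqref{series}. A high syzygy of this module is maximal Cohen-Macaulay, so $2^{(n-1)/2}$ divides $c(-1)$. This proves the claim for $n\geq13$. For $n=11$ the signature is $(12,2)$, and complex conjugation interchanges the two families. As the syzygy is real, its spinor summands come in conjugate pairs with equal shifts. This supplies the missing factor $2$.

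If $d\leq7$, then $c(-1)\leq2(d-1)(d-2)\leq60$ by~\eqref{genus}. If $d=8$, then $(1+z)^4-c(z)$ vanishes at $1$, and its quotient by $(1-z)^{n+1}$ has nonnegative coefficients by Lemma~\ref{bound}. So $c'(1)\geq32$, whence $g=3c(1)-c'(1)+1\leq17$ and $c(-1)\leq20$. In either case $c(-1)\leq0$, that is,
\begin{equation}\label{genus2}
g\leq d-1+2(c_0+c_1).
\end{equation}

Suppose $\dim U\leq2$. Then $c_0=0$ and $p_g(X_2)=c_1\leq2$, so $K_{X_2}-H$ is not effective. Riemann-Roch gives $5\geq\chi(X_2,H)=2+c_1+2d-g$. By~\eqref{genus2}, $d\leq c_1+2\leq4$.

Suppose $\dim U\geq3$. By Lemma~\ref{linear}, $U$ is a space of linear forms times one rational section $\eta_0$ of $K+(n-3)H$. Let $1\leq j\leq3$ and $\dim U\geq j+2$. Then the poles of $\eta_0$ lie over a linear space of dimension $n-j$. This is too large to be contained in ${\mathcal Q}$, so it meets $X$ in dimension less than $n-j$, and $X_j$ misses the poles. Thus $K_{X_j}+(j-3)H$ is effective. For $j=1$ we get $g\geq2d+1$. If $\dim U\geq4$ and $c_0=0$, then $j=2$ gives $\dim U=p_g(X_2)\geq5$, and $j=3$ gives the contradiction $p_g(X_3)>0$. As $\dim U\leq n+3$, we conclude that $(c_0,c_1)$ is $(0,3)$ or $(1,2)$. Now~\eqref{genus2} gives $2d+1\leq d+5$.

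Hence $d=4$. The quotient of $\Phi$ by the local equations of ${\mathcal X}$ is then a section of a bundle of degree $0$ on each line. If it vanishes at a point, it vanishes on the whole line, hence at its focal points, hence on all lines of the four leaves. As $M$ is connected, it then vanishes everywhere, which contradicts the fact that $X$ is reduced.
\end{proof}

\begin{corollary}\label{roots}
In any splitting of $V$ and for any $x\in S^n$, the trigonometric polynomial $\Phi(x,e^{\ii\tau})$ has the eight real roots $\tau_j(x)$. Multiple roots occur only at focal points and have multiplicity two. Every real line in $X$ is a line of $M$.
\end{corollary}

\begin{proof}
By the proposition and the proof of Lemma~\ref{sheets}, $\Phi_\tau\neq0$ at nonfocal points and $\Phi_{\tau\tau}\neq0$ at focal points. At a nonfocal point of $L$, the only real null plane in $L^\perp$ is $L$. So the eight sheets are generically distinct and exhaust the roots. A real line in $X$ is null, so it contains a nonfocal point, and the last assertion follows.
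\end{proof}

\section{The normal form of the quartic}
In this section we use only $m_1\neq m_2$ and the conclusion of Proposition~\ref{quartic}.

\subsection{Two identities}
Gradients and Laplacians on $V$ are taken with respect to $Q$. Put $N=\nabla\Phi$. For $y\in L$, the vector $N(y)$ is orthogonal to $L^\perp$, so $N(y)\in L$. Hence $\la N,N\ra\equiv r\Phi$ mod $Q$ for a quadratic form $r$. Replacing $\Phi$ by $\Phi-rQ/16$, we obtain
\begin{equation}\label{eik}
\la N,N\ra=Q\Psi
\end{equation}
with $\Psi$ a quartic. On the null cone the Hessian then satisfies $\Phi''y=3N$ and $\Phi''N=\Psi y$. So for $y\in L$ it preserves $L$ and $L^\perp$, and it has trace zero on $L$ and on $V/L^\perp$. Differentiating the section $N(Y)$ of $L$ and using~\eqref{dY}, we see that
\begin{equation}\label{hess}
\Phi''(y)\ \text{acts on}\ D_i\subset L^\perp/L\ \text{as}\ h_i:=\ell_i(N(y))/\ell_i(y).
\end{equation}
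Let $\D$ be differentiation along $N$, and put $T=\Delta\Phi/(m_1-m_2)$. We use the same letter for a quadratic form and its polarization.

\begin{lemma}\label{T}
On each line of $M$, the form $T$ is definite and $T(K_1,K_3)=T(K_2,K_4)=0$. Moreover,
\begin{equation}\label{Theta}
\D(4\Psi-3T^2)=0\quad\text{on }X.
\end{equation}
\end{lemma}

\begin{proof}
On $L$ we have $\D\ell_i=h_i\ell_i$ and $\D^2\ell_i=\Psi\ell_i$, so $\D h_i=\Psi-h_i^2$. The binary quartic $y\wedge N$ is a nonzero multiple of $\ell_1\ell_2\ell_3\ell_4$ and is annihilated by $\D$. Hence $\sum h_i=0$, and so $\sum h_i^2=4\Psi$. As $\Delta\Phi=\sum m_ih_i$,
$$T=h_1+h_3=-h_2-h_4.$$
Thus $2\D T=h_2^2+h_4^2-h_1^2-h_3^2$ and $\sum h_i^3=-3T\D T$. This gives $4\D\Psi=-2\sum h_i^3=6T\D T$, which is~\eqref{Theta}.

Being divergence free, $N|_L$ is a multiple of the Hamiltonian field of $\ell_1\ell_2\ell_3\ell_4$. Write $\ell_2\ell_4=\alpha\ell_1^2+\beta\ell_1\ell_3+\gamma\ell_3^2$. Then $\alpha\gamma<0$, because the two pairs of roots interlace, and $h_1+h_3$ is a nonzero multiple of $\alpha\ell_1^2-\gamma\ell_3^2$. The pair $K_2,K_4$ is treated in the same way.
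\end{proof}

\subsection{A critical point of the Lie curvature}
Given a splitting, every form on $V$ is congruent mod $Q$ to a unique sum of terms $f(x)t^k$ and $f(x)\bar t^k$. We call the coefficient of $t^k$ its \emph{$k$th mode}.

\begin{lemma}\label{normal}
After scaling $\Phi$, there is a splitting of $V$ in which $T$ has only a $0$th mode and $\Phi$ is congruent mod $Q$ to
\begin{equation}\label{nf}
\Phi^\flat=2\operatorname{Re}\big(t^4+B(x)t^2+E(x)t\big)+F_0(x).
\end{equation}
Here $B$ is a complex quadratic form, $E$ a complex cubic, and $F_0$ a real quartic.
\end{lemma}

\begin{proof}
Let $p$ be a critical point of the Lie curvature. Choose a frame $u\mapsto Y_u$, $u\in\R^2$, of $L$ near $p$ in which $K_1,K_2,K_3$ are, after scaling, $Y_{u_1},Y_{u_2},Y_{u_3}$ with constant $u_i$. Then $K_4=Y_{u_4}$ with $u_4$ constant to first order at $p$. For $e\in D_i(p)$, the Dupin condition gives $dY_{u_i}(e)=cY_{u_i}$. So
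$$dY_u(e)=cY_u+\ell_i(Y_u)\hat e$$
for all $u$, with $\hat e\in L_p^\perp$ a lift of $e$. Let $\Pi\supset L_p$ be the orthogonal complement of these lifts. It has signature $(2,2)$, and the tangent space of $\K_i$ lies in $\Pi^\perp+\R K_i$.

Write $\Pi=\R^2\otimes\R^2$, with null vectors $a\otimes b$, so that $L_p$ is a line $b={\rm const}$. The line $L_i$ of the other ruling through $K_i$ is normal to $\K_i$, so it is a line of $M$. For $e\in\Pi^\perp$, the form $\la N,e\ra$ has bidegree $(3,3)$ in $(a,b)$ and vanishes on the four lines $L_i$. So it vanishes identically, and
\begin{equation}\label{inv}
N(y)\in\Pi\otimes\C\quad\text{for all null }y\in\Pi\otimes\C.
\end{equation}
Likewise $\Phi(a\otimes b)=f(a)g(b)$, where the roots of $f$ are the $L_i$. By~\eqref{inv}, the zeros of $g$ on $L_1$ are the singular points of $X$ on $L_1$. So $g$ has four distinct real roots. By Corollary~\ref{roots}, $\Pi$ contains eight lines of $M$, whose sixteen intersections are their focal points. At such a point $K$ both lines are normal to the focal submanifold, whose tangent space therefore lies in $\Pi^\perp+\R K$.

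Take any of the eight lines $L$, and a principal vector $e\in D_i$ there, with lift $\hat e\in\Pi^\perp$. Differentiate $T(K_1,K_3)=T(K_2,K_4)=0$ along $e$. We find that the symmetric product of $\ell_i$ and $T(\hat e,\cdot)$ on $L$ vanishes on both pairs. So it is a multiple of the definite form $T|_L$, and therefore zero. Thus $T(\Pi^\perp,\Pi)=0$.

By Lemma~\ref{T}, the restrictions of $T$ to the four lines of one ruling are proportional. So $T(a\otimes b)=\pm|a|^2|b|^2$ for suitable identifications of the two factors with $\C$. The roots of $f$ form two orthogonal pairs, so $f$ is a combination of $a^4,|a|^4,\bar a^4$ in which $a^4$ does occur. The same is true of $g$. Put $t=ab$ and $z=a\bar b$. After scaling, and conjugating $b$ if necessary, $Q|_\Pi=|z|^2-|t|^2$. Take $\R^{n+1}$ to be the sum of $\Pi^\perp$ and the $z$-plane. Then $T$ has only a $0$th mode. The $4$th mode of $\Phi$ is nonzero, and we make it $1$ by rotating $t$ and scaling $\Phi$. The $3$rd mode is a linear form in $x$. It vanishes on the $z$-plane by the shape of $fg$, and on $\Pi^\perp$ by~\eqref{inv} at the complex point $x=0$, $t=1$, $\bar t=0$.
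\end{proof}

For a symmetric matrix $B$, let $\partial_B$ be differentiation along the vector field $Bx$. Put $\rho=|x|^2$. We have
\begin{equation}\label{flat}
|\nabla_x\Phi^\flat|^2-4\Phi^\flat_t\Phi^\flat_{\bar t}\equiv r\Phi^\flat\mod Q
\end{equation}
for a real quadratic form $r$. Modes $6$ and $5$ show that we may take $r=r(x)$. Modes $4,3,2$ then read
\begin{gather}
r=4B^2(x),\label{m4}\\
\partial_BE=4\bar E,\label{m3}\\
4\partial_BF_0+\la\nabla E,\nabla E\ra=32\rho\bar B(x)+rB(x),\label{m2}
\end{gather}
where $B^2(x)=\la B^2x,x\ra$.

Write $B=B_1+\ii B_2$. By~\eqref{m4}, $B^2$ is real, that is, $B_1B_2=-B_2B_1$. So $\R^{n+1}$ is an orthogonal sum of common eigenlines, on which $B_1$ or $B_2$ vanishes, and of planes on which
$$B_1=\beta_1\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad B_2=\beta_2\begin{pmatrix}0&1\\1&0\end{pmatrix}.$$
Consequently $\C^{n+1}$ is spanned by vectors $\epsilon$ such that
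\begin{equation}\label{eps}
B\epsilon=s\bar\epsilon,\qquad B\bar\epsilon=s'\epsilon,\qquad s,s'\in\R.
\end{equation}
On a plane we take $(1,\pm\ii)$, so that $\{s,s'\}=\{\beta_1\pm\beta_2\}$. On a line we take a real vector, multiplied by $e^{-\ii\pi/4}$ if $B_2\neq0$ there.

\begin{lemma}\label{small}
All these numbers satisfy $|s|,|s'|<4$.
\end{lemma}

\begin{proof}
Put $w_j=e^{\ii\tau_j(x)}$. By~\eqref{nf}, $\prod w_j=1$ and $\sum w_j^2=-2B(x)$. There are no triple roots, so $|B(x)|<4$. This settles the lines.

On the unit circle of a plane, with a suitably oriented angle $\phi$, we have $2B(x)=se^{2\ii\phi}+s'e^{-2\ii\phi}$. Differentiating, we get for almost all $\phi$
$$\sum_j(1+\tau_j')w_j^2=-2se^{2\ii\phi}.$$
The weights $1+\tau_j'$ lie in $[0,2]$ and add up to $8$. So $|s|\leq4$. In the case of equality, at least four of the $w_j^2$ equal $-se^{2\ii\phi}/4$. Then a null curve consists of double roots, which is impossible since the focal submanifolds are spacelike. Reversing the orientation takes care of $s'$.
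\end{proof}

\subsection{The antipodal symmetry}
We need a fact from linear algebra.

\begin{lemma}\label{matrix}
Let $\Gamma=(\gamma_{ij})_{0\leq i,j\leq3}$ be real symmetric, with $\gamma_{ii}=1$ and $|\gamma_{ij}|<1$ for $i\neq j$. Put $\kappa=\gamma_{01}\gamma_{23}+\gamma_{02}\gamma_{13}+\gamma_{03}\gamma_{12}$. Suppose that $a\in\R^4$ satisfies $\Gamma a=0$ and, for all $i$,
$$R_i:=\sum_{j\neq i}\gamma_{kl}a_j+\Big(\kappa-2\prod_{j\neq i}\gamma_{ij}\Big)a_i=0,$$
where $\{i,j,k,l\}=\{0,1,2,3\}$. Then $a=0$.
\end{lemma}

\begin{proof}
Regard $\Gamma$ as the Gram matrix of vectors $n_i$ in $\R^4/\ker\Gamma$. Any two of them span a Euclidean plane, and $\sum a_in_i=0$. Suppose $a\neq0$. If $a_0=0$, then the vectors $v_i=a_in_i$, $i=1,2,3$, are nonzero with sum zero, and
$$a_1a_2a_3R_0=-2\big(|v_1|^2|v_2|^2-\la v_1,v_2\ra^2\big)\neq0.$$
So, by symmetry, no $a_i$ vanishes.

Give the edge $ij$ of the complete graph on four vertices the weight $w_{ij}=-\gamma_{ij}a_ia_j$, so that $a_i^2=\sum_{j\neq i}w_{ij}$. Substitution gives
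$$a_0^2a_1a_2a_3R_0=2w_{01}w_{02}w_{03}-2a_0^2(w_{12}w_{13}+w_{12}w_{23}+w_{13}w_{23}).$$
The first term is twice the weight of the star at $0$. The second is twice the total weight of the spanning trees having $0$ as an end vertex. Summing over the four vertices, we see that the total weight of all spanning trees is zero. By the matrix-tree theorem, $\Gamma$ has rank $2$.

Write $n_i=e^{\ii\phi_i}$ with $\phi_0=0$, and let $q(v)=\sum_ja_j\prod_{k\neq j}\la v,n_k\ra$. Inserting $\gamma_{jk}=\cos(\phi_j-\phi_k)$, we obtain
$$2q(n_0)-R_0=\operatorname{Re}\Big(e^{\ii(\phi_1+\phi_2+\phi_3)}\sum_ja_je^{-\ii\phi_j}\Big)=0.$$
By symmetry, the binary cubic $q$ vanishes at all four $n_i$, so $q=0$. Evaluating at $v\perp n_j$ gives $a_j=0$, a contradiction.
\end{proof}

\begin{proposition}\label{even}
$E=0$.
\end{proposition}

\begin{proof}
In~\eqref{eik} we may take $\Phi=\Phi^\flat-rQ/16$. Up to a $0$th mode, $\Psi$ is then
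$$\big(\la\nabla\Phi^\flat,\nabla\Phi^\flat\ra-r\Phi^\flat\big)/Q-\la\nabla r,\nabla\Phi^\flat\ra/8.$$
In the numerator, the only terms of positive mode that contain $t\bar t=\rho-Q$ are $-32\bar B(x)t^3\bar t$ and $4(\partial_B\bar E)t^2\bar t$. So $\Psi$ has no modes above $2$, and its $2$nd and $1$st modes are given by
$$\Psi_2=32\bar B-2B^3,\qquad \Psi_1=-4\partial_B\bar E-\partial_{B^2}E.$$
By Lemma~\ref{normal}, $\Theta=\Psi-3T^2/4$ has the same positive modes. Let $\Theta^\flat$ be the sum of its modes, as in~\eqref{nf}. On the null cone $N=\nabla\Phi^\flat-ry/8$. So~\eqref{Theta} says that
$$2\la\nabla\Phi^\flat,\nabla\Theta^\flat\ra\equiv r\Theta^\flat+r'\Phi^\flat\mod Q$$
for a quadratic form $r'$. This is the linearization of~\eqref{flat}. As before $r'=r'(x)$, and mode $3$ is
$$\partial_{\Psi_2}E+\partial_B\Psi_1=4\bar\Psi_1.$$
Since $B^2$ is real and commutes with $B$, this becomes, by~\eqref{m3},
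$$(48\partial_{\bar B}-2\partial_{B^3}-\partial_B^3)E=0.$$
View $E$ as a symmetric trilinear form and put $E^B=E(B\cdot,B\cdot,B\cdot)$. Expanding $\partial_B^3$ slot by slot, we arrive at
\begin{equation}\label{second}
16\partial_{\bar B}E-\partial_{B^2}\partial_BE-2E^B=0.
\end{equation}

Take any three vectors $\epsilon_1,\epsilon_2,\epsilon_3$ as in~\eqref{eps}. Let $a_0=E(\bar\epsilon_1,\bar\epsilon_2,\bar\epsilon_3)$. For $i=1,2,3$, let $a_i$ be the value of $E$ on $(\epsilon_1,\epsilon_2,\epsilon_3)$ with only the $i$th entry conjugated. Let $\Lambda$ be the symmetric matrix with zero diagonal, $\Lambda_{0i}=s_i$ and $\Lambda_{jk}=s_i'$ for $\{i,j,k\}=\{1,2,3\}$. Then~\eqref{m3} gives $\Lambda a=4\bar a$. Conjugating $B$ interchanges $s$ and $s'$, so~\eqref{second} gives, for $0\leq i\leq3$,
$$16\sum_{j\neq i}\Lambda_{kl}a_j-\Big(\sum_{m=1}^3s_ms_m'\Big)(\Lambda a)_i-2\Big(\prod_{j\neq i}\Lambda_{ij}\Big)a_i=0.$$
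By Lemma~\ref{small}, we may apply Lemma~\ref{matrix} to $\operatorname{Re}a$ with $\Gamma=I-\Lambda/4$, and to $\operatorname{Im}a$ with $\Gamma=I+\Lambda/4$. So $a=0$, and $E=0$.
\end{proof}

\section{Deformations of the isoparametric hypersurfaces}
In this section $G$ is any quartic with $|\nabla G|^2=16\rho G$ that is not constant on $S^n$. Then $\rho^2-G$ has the same properties. We put $F=2G-\rho^2$, and define $M_\pm$ and deformation data as in the introduction. The quadratic forms in the next lemma were studied by Solomon~\cite{So}; see also~\cite{GT}.

\begin{lemma}\label{quadric}
$\partial_CG=0$ if and only if $C(x)=0$ on $M_+$.
\end{lemma}

\begin{proof}
On $M_+$ we have $\nabla G=4x$, which gives one direction. For the other, the spherical gradient of $G$ has square norm $16G(1-G)$. So a noncritical point lies on a great circle $x=\cos s\,x_0+\sin s\,x_1$ along which $G=\cos^22s$ and $\nabla G=4\cos2s\,(\cos2s\,x-\sin2s\,x')$. As $x_0,x_1\in M_+$, we have $C(x)=\sin2s\,\la Cx_0,x_1\ra$ and $\la Cx,x'\ra=\cos2s\,\la Cx_0,x_1\ra$. Hence $\partial_CG=0$.
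\end{proof}

Suppose a quartic $\tilde G$ satisfies $\partial_C\tilde G=0$ and $|\nabla\tilde G|^2=16S(x)\tilde G$, where $S$ commutes with $C$. Evaluating this equation at $e^{sC}x$ and taking linear combinations, we get
\begin{equation}\label{twist}
\la f(-C)\nabla\tilde G,\nabla\tilde G\ra=16\la Sf(C)x,x\ra\,\tilde G
\end{equation}
for every real function $f$.

\begin{proposition}\label{construct}
Let $(C,P,\varphi)$ be deformation data. For $0\leq\varepsilon\leq1$, let $M_\varepsilon$ be defined by~\eqref{main} with $(\varepsilon C,P,\varepsilon\varphi)$ and a fixed $\theta$. Then the $M_\varepsilon$ form a smooth isotopy of compact proper Dupin hypersurfaces, along which the multiplicities do not change. Moreover, $M_0=\{F=\cos2\theta\}$ has constant principal curvatures.
\end{proposition}

\begin{proof}
We drop $\varepsilon$ from the notation. Put $\hat G=G-P(x)^2$. If $P\neq0$, then Lemma~\ref{quadric} applied to $\rho^2-G$ gives $\partial_PG=4\rho P(x)$. It follows in every case that $\partial_C\hat G=\partial_P\hat G=0$ and $|\nabla\hat G|^2=16\rho\hat G$. Taking iterated commutators with $C$, we see that $\hat G$ is also annihilated by all $\partial_{C^{2k}P}$, hence by $\partial_{C'}$. By~\eqref{twist}, $\tilde G(x)=\hat G(S^{1/4}x)$ satisfies
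\begin{equation}\label{Gt}
\partial_C\tilde G=\partial_{C'}\tilde G=0,\qquad|\nabla\tilde G|^2=16S(x)\tilde G.
\end{equation}
In particular $\tilde G\geq0$. Put
\begin{equation}\label{Phi}
\begin{gathered}
\Phi=r_1^2-r_2^2-\tilde G,\\
r_1=\cos\varphi\operatorname{Re}t^2+C(x),\qquad r_2=\sin\varphi\operatorname{Im}t^2+C'(x).
\end{gathered}
\end{equation}
Then~\eqref{main} is the slice $t^2=e^{\ii\theta}$ of $\Phi=0$. The gradients of $r_1,r_2,\tilde G$ are mutually orthogonal. On the null cone $\la\nabla r_1,\nabla r_1\ra=-4S(x)$, while $\la\nabla r_2,\nabla r_2\ra=4S(x)$ unless $r_2\equiv0$. So, on the null cone,
\begin{equation}\label{eik2}
\la\nabla\Phi,\nabla\Phi\ra=-16S(x)\Phi+\big(|\nabla\tilde G|^2-16S(x)\tilde G\big),
\end{equation}
where the last term vanishes. Thus $\Phi+S(x)Q$ satisfies~\eqref{eik}; let $N$ be its gradient. Suppose $\nabla\Phi=\kappa y$ at a real point of $\Phi=Q=0$. Pairing with $\nabla r_1$ and $\nabla r_2$ shows that either $\kappa=-4S(x)$ or $r_1=r_2=0$. In the latter case $\tilde G=0$ and $\kappa=0$. So at every real singular point,
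\begin{equation}\label{sing}
N=\pm2S(x)y\neq0.
\end{equation}

We show that the slice is a regular level set. Otherwise,~\eqref{eik2} gives a point of it where $\Phi_\tau=0$, that is,
$$r_1\cos\varphi\sin\theta+r_2\sin\varphi\cos\theta=0.$$
As $|r_2|\leq|r_1|$ and $\varphi<\theta$, this forces $r_1=r_2=0$. Then $Z(x)=-1$ for
$$Z=\frac{\cos\varphi}{\cos\theta}\,C+\frac{\sin\varphi}{\sin\theta}\,C'.$$
But $C$ and $C'$ anticommute, $C'^2\leq I-C^2$ and $C^2<\cos^2\theta\,I$, and so $Z^2<I$. This contradiction shows that the $M_\varepsilon$ form an isotopy.

By~\eqref{eik2}, $\Phi=0$ is a null hypersurface near the slice, and so it is ruled by null geodesics. After rotating $t$, these are the lines of $M_\varepsilon$. Hence~\eqref{hess} applies, and it shows that each curvature sphere $K$ satisfies $N(K)=\kappa K$ for some $\kappa$. By~\eqref{sing}, $\kappa\neq0$. The Hessian acts as $3\kappa$ on $K$, hence as $-3\kappa$ on $L/\R K$. So $K$ is a simple root of the binary quartic $y\wedge N$, which depends smoothly on the point and on $\varepsilon$. Therefore curvature spheres cannot merge or split, and the multiplicities are locally constant. Differentiating $N(K)=\kappa K$ in a corresponding principal direction, where $dK\in L$, gives $4\kappa\,dK\in\R K$. This is the Dupin condition.

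For $\varepsilon=0$ we have $\Phi=\cos^22\tau-G$, whose singular points satisfy $\sin4\tau=0$. So the principal curvatures of $M_0$ are constant.
\end{proof}

\section{Classification}
\begin{theorem}\label{Th}
Let $M$ be a compact connected embedded proper Dupin hypersurface with four principal curvatures in $S^n$, $n\geq11$. Then $M$ is Lie equivalent to $M(F,C,P,\varphi)$, where $F$ is the Cartan-M\"unzner polynomial of an isoparametric family with the multiplicities of $M$, and $(C,P,\varphi)$ are deformation data for $F$. This family is of OT-FKM type, unless it is the homogeneous one of multiplicities $\{4,5\}$.

Conversely, in any dimension, every $M(F,C,P,\varphi)$ is a compact connected proper Dupin hypersurface with four principal curvatures.
\end{theorem}

The converse is contained in Proposition~\ref{construct}. For the direct statement we start from~\eqref{nf} with $E=0$. Equation~\eqref{m2} becomes
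\begin{equation}\label{dF}
\partial_{B_1}F_0=(r/4+8\rho)B_1(x),\qquad\partial_{B_2}F_0=(r/4-8\rho)B_2(x),
\end{equation}
where $r/4=B_1^2(x)-B_2^2(x)$.

\subsection{The spectrum of $B$}
Let $V_\alpha$ be the joint eigenspaces of $B_1^2$ and $B_2^2$, with eigenvalues $a_\alpha$ and $b_\alpha$. Put
$$\chi_\alpha(u)=8u^2-(a_\alpha-b_\alpha)u+a_\alpha+b_\alpha-8.$$
Then $\chi_\alpha(-1)=2a_\alpha$, $\chi_\alpha(1)=2b_\alpha$, and the discriminant is $\prod_\pm\big(16-(\sqrt{a_\alpha}\pm\sqrt{b_\alpha})^2\big)$. By Lemma~\ref{small}, $\chi_\alpha$ has two distinct roots $u,u'$ in $[-1,1]$, and
\begin{equation}\label{ab}
a_\alpha=4(1+u)(1+u'),\qquad b_\alpha=4(1-u)(1-u').
\end{equation}

\begin{lemma}\label{pair}
Any two of the $\chi_\alpha$ have a common root.
\end{lemma}

\begin{proof}
Let $\alpha\neq\gamma$. If $a_\alpha=a_\gamma=0$ or $b_\alpha=b_\gamma=0$, then $-1$ or $1$ is a common root. Otherwise, by anticommutativity, each of $B_1,B_2$ is traceless on at least one of $V_\alpha,V_\gamma$.

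Regard the part of $F_0$ of bidegree $(2,2)$ on $V_\alpha\oplus V_\gamma$ as a bilinear form $f$ on pairs of symmetric matrices. Let $m=\dim V_\alpha\dim V_\gamma$. Evaluating the first equation of~\eqref{dF} on $(B_1,I)$ and on $(I,B_1)$ gives
\begin{align*}
2a_\alpha f(I,I)+2f(B_1,B_1)&=m(8+a_\gamma-b_\gamma)a_\alpha,\\
2a_\gamma f(I,I)+2f(B_1,B_1)&=m(8+a_\alpha-b_\alpha)a_\gamma.
\end{align*}
Subtract these, and do the same for $B_2$. With $u=f(I,I)/(4m)$ and $\delta=a_\gamma b_\alpha-a_\alpha b_\gamma$, we get
$$8(u-1)(a_\alpha-a_\gamma)=\delta=8(u+1)(b_\alpha-b_\gamma).$$
If $\delta=0$, then $a_\alpha=a_\gamma\neq0$ or $b_\alpha=b_\gamma\neq0$, and $\delta=0$ then forces $\alpha=\gamma$. So $\delta\neq0$. Multiplying $\delta=a_\alpha(b_\alpha-b_\gamma)-b_\alpha(a_\alpha-a_\gamma)$ by $8(1-u^2)$ now gives $\chi_\alpha(u)=0$. Likewise $\chi_\gamma(u)=0$.
\end{proof}

Let $u=\cos2\varphi$ with $0\leq\varphi<\pi/2$, and restrict $x$ to the sum of those $V_\alpha$ for which $\chi_\alpha(u)=0$. Put $C=B_1/(4\cos\varphi)$. If $\varphi>0$, put $C'=B_2/(4\sin\varphi)$. If $\varphi=0$, then $B_2=0$ on this space and we put $C'=0$. By~\eqref{ab},
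\begin{equation}\label{C2}
C^2=(1+u')/2\ \text{ on }V_\alpha,\qquad C^2+C'^2=I\ \text{ if }\varphi>0.
\end{equation}
Completing squares in~\eqref{nf}, we find that on the null cone $\Phi^\flat/4$ has the form~\eqref{Phi} with
$$\tilde G=u\rho^2/2+C(x)^2-C'(x)^2-F_0/4.$$
Here $r/4=16(C^2(x)-\rho\sin^2\varphi)$, so~\eqref{dF} gives
$$\partial_C\tilde G=C(x)\big(2u\rho+4C^2(x)-2\rho-r/16\big)=0.$$
In the same way $\partial_{C'}\tilde G=0$.

\begin{lemma}\label{common}
The $\chi_\alpha$ have a common root, and their other roots all lie on one side of it.
\end{lemma}

\begin{proof}
Suppose $\chi_\alpha$ and $\chi_\gamma$ have the common root $u=\cos2\varphi$ and other roots $u'<u<u''$. On $V_\alpha\oplus V_\gamma$ the operators $C\pm C'$ are involutions. We can choose the sign so that $C\pm C'$ has a common eigenvalue $\varepsilon=\pm1$ on both summands. Indeed, both eigenvalues occur on a summand where $C$ and $C'$ are nonzero. If neither summand is of this kind, then $C=0$ on $V_\alpha$ and $C'=0$ on $V_\gamma$, and the sign can be adjusted.

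By~\eqref{C2}, there is a unit $\varepsilon$-eigenvector $x$ with $C^2(x)=\cos^2\varphi$. Anticommutativity gives $C(x)=\varepsilon\cos^2\varphi$ and $\pm C'(x)=\varepsilon\sin^2\varphi$. Also $4\varepsilon\tilde G(x)=\partial_{C\pm C'}\tilde G(x)=0$. So for $t^2=-\varepsilon e^{\pm\ii s}$,
$$\Phi^\flat/4=\big(1-\cos(s-\varphi)\big)\big(\cos2\varphi-\cos(s+\varphi)\big).$$
This has a triple root at $s=\varphi$, contrary to Corollary~\ref{roots}.

By Lemma~\ref{pair}, the root pairs are pairwise intersecting sets of two elements. So they have a common element, or they are the three sides of a triangle. In a triangle, the middle root is in the situation just excluded.
\end{proof}

\subsection{End of the proof of Theorem~\ref{Th}}
Replacing $t$ by $e^{\ii\pi/4}t$ and $\Phi$ by $-\Phi$ interchanges $a_\alpha$ and $b_\alpha$, and so changes the sign of all roots. We may therefore assume that the common root $u=\cos2\varphi$ is the largest. The form~\eqref{Phi} now holds on all of $\R^{n+1}$, and $S=\cos^2\varphi\,I-C^2$ is positive definite by~\eqref{C2}.

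The computation~\eqref{eik2} used only the first half of~\eqref{Gt}. Its left side vanishes on $X$, and $X$ has real points over every $x\in S^n$. So the second half of~\eqref{Gt} holds too. By~\eqref{twist} with $f(\pm C)=S^{-1/2}$, the quartic $\hat G(x)=\tilde G(S^{-1/4}x)$ satisfies
$$|\nabla\hat G|^2=16\rho\hat G,\qquad\partial_C\hat G=\partial_{C'}\hat G=0.$$

Put $P=(I-C^2)^{-1/2}C'$. If $\varphi>0$, then $P$ is the sign of the invertible matrix $C'$. It is an involution that anticommutes with $C$, and we claim that $\partial_P\hat G=0$. If $\hat G$ is constant on $S^n$, then $\partial_{C'}\hat G=0$ forces $\hat G=0$. Otherwise, apply~\eqref{twist} to $\hat G$, $C'$ and $f=\operatorname{sign}$ at a point of $S^n$ where $\hat G=1$. There $\nabla\hat G=4x$, so $P(x)=0$, and Lemma~\ref{quadric} proves the claim.

It follows that $G=\hat G+P(x)^2$ satisfies $|\nabla G|^2=16\rho G$ and $\partial_CG=0$, as well as $\partial_P(\rho^2-G)=0$. If $G=0$, then $P=0$ and $\Phi=r_1^2$. If $G=\rho^2$, then $C=0$ and $\Phi\equiv-(\operatorname{Im}t^2+\sin\varphi\,P(x))^2$ mod $Q$. Both are impossible, since $X$ is reduced. So $G$ is not constant on $S^n$, and by Lemma~\ref{quadric}, $(C,P,\varphi)$ are deformation data for $F=2G-\rho^2$.

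We can now apply Proposition~\ref{construct}. Each line of $M$ has exactly one point with $t=e^{\ii\theta/2}$. By Corollary~\ref{roots}, these points fill the slice $M_1$, and they are smooth points of $X$. So, after rotating $t$, the lines of $M$ are the lines of $M_1$. That is, $M$ is Lie equivalent to $M_1=M(F,C,P,\varphi)$. Then $M_0$ is a connected isoparametric hypersurface with four principal curvatures and the multiplicities of $M$. Since $F=\cos4\tau$ along its normal circles, $F$ is its Cartan-M\"unzner polynomial. The classification~\cite{CCJ1},~\cite{Ch2} recalled in the introduction identifies the family. This proves Theorem~\ref{Th}.

\begin{corollary}
For $n\geq11$, every compact connected embedded proper Dupin hypersurface with four principal curvatures in $S^n$ is, after a Lie sphere transformation, isotopic to an isoparametric hypersurface through proper Dupin hypersurfaces. In particular, it is diffeomorphic to an isoparametric hypersurface.
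\end{corollary}

\begin{remark}
$M(F,C,P,\varphi)$ is Lie equivalent to an isoparametric hypersurface only if $C=0$ and $\varphi=0$. Indeed, by~\eqref{sing}, the hypersurface determines $S(x)$ at the four focal points of each line, and hence mod $Q$, up to a constant factor. The $t$-plane is the only negative definite eigenspace of this form on $V$. So it is a Lie invariant, and so is the vanishing of $B=4(\cos\varphi\,C+\ii\sin\varphi\,C')$.

Let $F=|x|^4-2\sum_{a=0}^mP_a(x)^2$ for a Clifford system $P_0,\dots,P_m$. The data $(hP_0,0,0)$ give the examples of Pinkall and Thorbergsson~\cite{PT}. If the system extends by a matrix $P_{m+1}$, then $(hP_0,P_{m+1},\varphi)$ is a family with two parameters. On $\R^8$ its members are preimages under the Hopf map, as in the construction of Miyaoka and Ozawa~\cite{MO}. For the pairs $\{2,2\}$ and $\{4,5\}$, one focal submanifold consists of the unit decomposable vectors of $\Lambda^2\R^5$ or $\Lambda^2\C^5$. A small multiple of the real part of a Pl\"ucker quadric then serves as $C$, so these two families have nontrivial Dupin deformations as well.
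\end{remark}

\begin{remark}
For the pairs $\{1,2\}$ and $\{1,3\}$, the only step missing from our proof is Proposition~{\rm\ref{quartic}}. For $\{1,1\}$ and $\{2,2\}$, the quadratic form $T$ is not available either. We make no claim that~\eqref{main} exhausts the examples in these four cases.
\end{remark}

\begin{thebibliography}{99}
\bibitem{BEH} R.-O. Buchweitz, D. Eisenbud and J. Herzog, \emph{Cohen-Macaulay modules on quadrics}, Lecture Notes in Math. 1273, Springer, 1987, 58--116.
\bibitem{Ce} T. Cecil, \emph{Lie Sphere Geometry}, 2nd ed., Springer, 2008.
\bibitem{CCJ1} T. Cecil, Q.-S. Chi and G. Jensen, \emph{Isoparametric hypersurfaces with four principal curvatures}, Ann. of Math. 166 (2007), 1--76.
\bibitem{CCJ2} T. Cecil, Q.-S. Chi and G. Jensen, \emph{Dupin hypersurfaces with four principal curvatures, II}, Geom. Dedicata 128 (2007), 55--95.
\bibitem{CCJ3} T. Cecil, Q.-S. Chi and G. Jensen, \emph{On Kuiper's question whether taut submanifolds are algebraic}, Pacific J. Math. 234 (2008), 229--247.
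\bibitem{Ch1} Q.-S. Chi, \emph{A new look at Condition A}, arXiv:0907.0377.
\bibitem{Ch2} Q.-S. Chi, \emph{Isoparametric hypersurfaces with four principal curvatures}, II, Nagoya Math. J. 204 (2011); III, J. Differential Geom. 94 (2013); IV, J. Differential Geom. 115 (2020).
\bibitem{DFT} M. Dajczer, L. Florit and R. Tojeiro, \emph{Reducibility of Dupin submanifolds}, Illinois J. Math. 49 (2005), 759--791.
\bibitem{DN} J. Dorfmeister and E. Neher, \emph{Isoparametric triple systems of algebra type}, Osaka J. Math. 20 (1983), 145--175.
\bibitem{FKM} D. Ferus, H. Karcher and H.-F. M\"unzner, \emph{Cliffordalgebren und neue isoparametrische Hyperfl\"achen}, Math. Z. 177 (1981), 479--502.
\bibitem{GL} J. Ge, T. Li, C. Wang, Z. Xie and Y. Zhou, \emph{On the geometry of proper Dupin hypersurfaces with constant Lie curvatures}, arXiv:2612.41237.
\bibitem{GT} J. Ge and Z. Tang, \emph{Isoparametric polynomials and sums of squares}, arXiv:1811.05587.
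\bibitem{Ko} J. Koll\'ar, \emph{Rational Curves on Algebraic Varieties}, Springer, 1996.
\bibitem{La} R. Lazarsfeld, \emph{Positivity in Algebraic Geometry I}, Springer, 2004.
\bibitem{Mi} R. Miyaoka, \emph{Dupin hypersurfaces and a Lie invariant}, Kodai Math. J. 12 (1989), 228--256.
\bibitem{MO} R. Miyaoka and T. Ozawa, \emph{Construction of taut embeddings and Cecil-Ryan conjecture}, in Geometry of Manifolds, Academic Press, 1989, 181--189.
\bibitem{Mu} H.-F. M\"unzner, \emph{Isoparametrische Hyperfl\"achen in Sph\"aren}, I, Math. Ann. 251 (1980), 57--71; II, Math. Ann. 256 (1981), 215--232.
\bibitem{OT} H. Ozeki and M. Takeuchi, \emph{On some types of isoparametric hypersurfaces in spheres}, I, T\^ohoku Math. J. 27 (1975), 515--559; II, T\^ohoku Math. J. 28 (1976), 7--55.
\bibitem{PT} U. Pinkall and G. Thorbergsson, \emph{Deformations of Dupin hypersurfaces}, Proc. Amer. Math. Soc. 107 (1989), 1037--1043.
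\bibitem{So} B. Solomon, \emph{Quartic isoparametric hypersurfaces and quadratic forms}, Math. Ann. 293 (1992), 387--398.
\bibitem{St} S. Stolz, \emph{Multiplicities of Dupin hypersurfaces}, Invent. Math. 138 (1999), 253--279.
\bibitem{Th} G. Thorbergsson, \emph{Dupin hypersurfaces}, Bull. London Math. Soc. 15 (1983), 493--498.
\end{thebibliography}

\end{document}
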